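\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{df}[theorem]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\cC}{\mathcal{C}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cT}{\mathcal{T}}
\newcommand*{\sg}{\mathfrak{S}}
\newcommand*{\Sch}{\mathbb{S}}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\sm}{\mathrm{sm}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Form}{Form}
\DeclareMathOperator{\sVec}{sVec}

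\title{Loop models, subfactorial edge-connection rank,\\ and Deligne's theorem beyond exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We characterize the multiplicative graph parameters whose $t$-th edge-connection matrix has rank $O(t^{(1-\varepsilon)t})$ for some $\varepsilon>0$. Up to exponential factors the rank grows like $t^{(1-1/d)t}$ for an integer $d$, and the parameter is computed by a finite system of contraction rules on stars with at most $d$ legs. The case $d=1$ consists of the mixed partition functions of Regts and Sevenster. The case $d=2$ consists of the partition functions of loop models, in which the number of colors may be any complex number.

We deduce an extension of Deligne's theorem on tensor categories. If a semisimple symmetric tensor category over $\C$ is generated by $Y$, then either $\dim\End(Y^{\otimes n})\geq n!^{\,2-o(1)}$, or the category has a tensor functor to a product of the category of super vector spaces and finitely many of the interpolation categories $\Rep(\mathrm{O}_\delta)$ and $\Rep(\mathrm{GL}_\delta)$.

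\medskip
\noindent\textbf{M.S.C. [2020]} Primary 05C31, 18M05; Secondary 15A72, 13A50
\end{abstract}

\section{Introduction}
De la Harpe and Jones \cite{HJ} turned the partition functions of statistical mechanics into graph parameters. Freedman, Lov\'asz and Schrijver \cite{FLS}, Szegedy \cite{Sz} and Schrijver \cite{S15} showed that such parameters can be recognized from their connection matrices. In all these results the ranks of the matrices grow at most exponentially. This paper describes the parameters that come next.

\paragraph{Edge-connection matrices}
Graphs are finite. They may have loops, parallel edges and \emph{circles}, that is, closed edges without vertices. A \emph{$t$-fragment} is a graph with $t$ open edge ends, labeled $1,\dots,t$. Joining the equally labeled ends of two $t$-fragments $F$ and $F'$ gives a graph $F*F'$. The \emph{edge-connection matrix} $M_{f,t}$ of a complex-valued graph parameter $f$ is indexed by the $t$-fragments and has entries $f(F*F')$.

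We call $f$ \emph{multiplicative} if $f(\emptyset)=1$ and $f(G\sqcup G')=f(G)f(G')$ for all $G,G'$. We say that $f$ has \emph{finite rank} if every $M_{f,t}$ does. In that case we put
\[
\alpha(f):=\liminf_{t\to\infty,\ t\text{ even}}\ \frac{\log(1+\rk M_{f,t})}{t\log t}.
\]

\paragraph{Exponential growth}
Regts and Sevenster \cite{RS} introduced \emph{mixed partition functions}, which use $k$ commuting and $2\ell$ anticommuting edge colors. They proved that these satisfy $\rk M_{f,t}\leq (k+2\ell)^t$ and conjectured a converse. Whistler recently proved their conjecture.

\begin{theorem}[\cite{RS,W}]\label{thm:whistler}
A multiplicative graph parameter $f$ is a mixed partition function if and only if there is an $r$ with $\rk M_{f,t}\leq r^t$ for all $t$.
\end{theorem}

His proof rests on Deligne's theorem \cite{D02}: a symmetric tensor category over $\C$ in which tensor powers grow at most exponentially has a tensor functor to the category $\sVec$ of super vector spaces.

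\paragraph{Faster growth}
Many parameters of finite rank are not covered by Theorem~\ref{thm:whistler}. An example pointed out in \cite{RS} is the circuit partition polynomial at a non-integer point. Lov\'asz \cite[Section 2.5.2]{L} asked, for vertex-connection matrices, for a description of all parameters of finite rank.

The situation for tensor categories is similar. Categories of superexponential growth were constructed by Deligne \cite{D07}, Knop \cite{K}, and Harman and Snowden \cite{HS}; see also \cite{KOK,Meir}. The simplest are Deligne's categories $\Rep(\mathrm O_\delta)$ and $\Rep(\mathrm{GL}_\delta)$, where $\delta\in\C\setminus\Z$. They are freely generated by a \emph{standard object} of dimension $\delta$, respectively with and without a symmetric self-duality. We know of no earlier theorem that recovers these categories from a bound on growth.

\paragraph{Our contributions}
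Let $f$ be multiplicative and of finite rank. We prove that
\[
\alpha(f)\in\{0,\tfrac12,\tfrac23,\tfrac34,\dots\}\quad\text{or}\quad\alpha(f)\geq1,
\]
and we identify the parameters belonging to each value below $1$. We have $\alpha(f)\le 1-1/d$ exactly when $f$ is the partition function of what we call a \emph{star model} of order at most $d$ (Theorem~\ref{thm:main}). Every value $1-1/d$ occurs. For $d=2$ the models can be listed explicitly: a bound $\rk M_{f,t}\leq C^tt^{t/2}$ holds if and only if $f$ is the partition function of a \emph{loop model} (Theorem~\ref{thm:loop}).

For semisimple tensor categories the values $\frac23,\frac34,\dots$ cannot occur, and we obtain the following.

\begin{theorem}\label{thm:cat}
Let $\cT$ be a semisimple symmetric tensor category over $\C$, generated by an object $Y$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\dim\End(Y^{\otimes n})\geq n!^{\,2-o(1)}$ as $n\to\infty$.
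\item[(b)] There are $m\geq0$, numbers $\delta_1,\dots,\delta_m\in\C\setminus\Z$ and a symmetric tensor functor
\[
\cT\to\sVec\boxtimes\,\cD_1\boxtimes\dots\boxtimes\cD_m,\qquad \cD_i\in\{\Rep(\mathrm O_{\delta_i}),\Rep(\mathrm{GL}_{\delta_i})\},
\]
that sends $Y$ to a direct sum of copies of the unit object, the standard objects, their duals, and the parity shifts of these.
\end{enumerate}
In case (b) there is a $C$ with $\dim\End(Y^{\otimes n})\leq C^nn!$ for all $n$.
\end{theorem}

All these results come from one algebraic fact. After Deligne's theorem has been applied to the exponentially growing part of the structure, the remaining algebra of tensors has no relations (Theorem~\ref{thm:free}). Its proof uses ideas from infinite-dimensional commutative algebra: the polynomiality criterion of Erman, Sam and Snowden \cite{ESS}, Snowden's use of super vector spaces \cite{Sn}, and the technique of adjoining generic vectors from \cite{Dr,BDES}. We prove the versions that we need.

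Section~\ref{sec:def} contains the definitions and the statements for graph parameters, and Section~\ref{sec:ex} gives examples. Sections~\ref{sec:tca}--\ref{sec:rank} contain the proofs. Tensor categories are treated in Section~\ref{sec:cat}.

\section{Definitions}\label{sec:def}
All fields contain $\C$. Subspaces of super vector spaces are graded, and the dimension of a super vector space is its total dimension. ``Homogeneous'' refers to parity. We use the Koszul sign rule throughout, and write $\pm$ for signs that play no role. The symmetric group is denoted by $\sg_t$, and $[t]=\{1,\dots,t\}$.

\subsection{Twisted commutative algebras}
A \emph{species} $N$ over a field $K$ assigns to each finite set $T$ a super vector space $N_T$, functorially for bijections. Equivalently, it is a sequence of representations $N_t=N_{[t]}$ of the groups $\sg_t$. An element of $N_T$ has \emph{legs} $T$ and \emph{degree} $|T|$. The tensor product of species is given by $(N\otimes N')_T=\bigoplus_{B\subseteq T}N_B\otimes N'_{T\setminus B}$.

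A \emph{twisted commutative algebra}, or \emph{tca}, is a species $S$ with an associative, unital and supercommutative product $S_T\otimes S_{T'}\to S_{T\sqcup T'}$. The factors of a product always have disjoint sets of legs. We write $S_sS_t\subseteq S_{s+t}$ for the image of $S_s\otimes S_t$, with the first factor on the first $s$ legs.

We call $S$ \emph{connected} if $S_\emptyset=K$. An element of a connected tca is \emph{decomposable} if it is a sum of products of two elements of positive degree. A \emph{generating system} is a subspecies $W$ with $W_\emptyset=0$ that is a complement to the decomposable elements in each positive degree. Generating systems exist by Maschke's theorem, and they generate $S$.

The free tca on a species $W$ with $W_\emptyset=0$ is
\begin{equation}\label{eq:sym}
\Sym(W)_T=\bigoplus_{\rho}\ \bigotimes_{B\in\rho}W_B,
\end{equation}
where $\rho$ runs over the set partitions of $T$. A connected tca $S$ is \emph{free} if $\Sym(W)\to S$ is an isomorphism for some generating system $W$. This then holds for every generating system, as one sees by filtering by the number of factors.

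Suppose that $W$ has finite total dimension and top degree $d$, and put $m=\dim W_d$. By \eqref{eq:sym},
\begin{equation}\label{eq:exp}
\sum_t\dim\Sym(W)_t\,\frac{x^t}{t!}=e^{w(x)},\qquad w(x):=\sum_{j=1}^d\dim W_j\,\frac{x^j}{j!}.
\end{equation}
It follows that
\begin{equation}\label{eq:growth}
\dim\Sym(W)_t\leq t!^{\,1-1/d}\Bigl(\frac{m}{(d-1)!}\Bigr)^{t/d}e^{o(t)},\quad\text{with equality for $t$ divisible by $d$.}
\end{equation}
For the upper bound, evaluate \eqref{eq:exp} at the positive $x$ with $x^d=(d-1)!\,t/m$. For the lower bound, use the $(dn)!/(d!^nn!)$ partitions of $[dn]$ into blocks of size $d$.

\subsection{Star models}
A \emph{contraction algebra} is a connected tca $S$ over $\C$, with each $S_t$ of finite dimension, together with natural even linear maps $c_{ij}=c_{ji}:S_T\to S_{T\setminus\{i,j\}}$ for distinct $i,j\in T$ and an even symmetric element $g\in S_2$. These must satisfy:
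\begin{itemize}
\item contractions along disjoint pairs of legs commute;
\item $c_{ij}(ab)=c_{ij}(a)\,b$ if $i$ and $j$ are legs of $a$;
\item if $i$ is a leg of $a$, then $c_{ij}(a\,g_{jk})$ is $a$ with the leg $i$ renamed $k$.
\end{itemize}
This is a linear version of the circuit algebras of \cite{BD}. Contracting all corresponding legs of $a,b\in S_t$ gives a number $\la a,b\ra$. We call $S$ \emph{nondegenerate} if this bilinear form is nondegenerate for every $t$. In that case the products $S_s\otimes S_t\to S_{s+t}$ are injective, as one sees by pairing with $S_sS_t$.

\begin{df}
A \emph{star model} is a contraction algebra $S$ that is free as a tca, $S=\Sym(W)$, together with an even $\sg_n$-invariant element $h_n\in S_n$ for each $n\geq0$. Its \emph{order} is the supremum of the degrees $d$ with $W_d\neq0$. Its \emph{partition function} $p_h(G)$ is obtained by placing $h_{\deg(v)}$ on the half-edges at each vertex $v$ of $G$, multiplying, and contracting along all edges. Each circle contributes a factor $c_{12}(g)$.
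\end{df}

One should think of a basis element of $W_d$ as a type of star with $d$ legs. Then $S_t$ is spanned by disjoint unions of stars, with no further relations. The contractions are determined by rules that rewrite a star with a loop, or two stars joined by an edge, as a linear combination of disjoint unions of stars. A model of finite order has finitely many such rules.

\subsection{Loop models}
Let $V=\C^{k|2\ell}$ carry a nondegenerate even supersymmetric bilinear form $[\cdot,\cdot]$. Let $A$ be a finite-dimensional associative unital superalgebra, possibly zero. Suppose that $A$ has an even linear involution $a\mapsto a^*$ and an even linear functional $\tau$ with
\[
(ab)^*=(-1)^{|a||b|}b^*a^*,\qquad \tau(ab)=(-1)^{|a||b|}\tau(ba),\qquad\tau(a^*)=\tau(a).
\]
Put $W_1=V$ and $W_2=A$. Write $v_i$ for $v\in V$ on the leg $i$, and $a_{ij}$ for $a\in A$ on the ordered pair of legs $(i,j)$, with $a_{ji}=(a^*)_{ij}$. Define
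\begin{equation}\label{eq:looprules}
c_{ij}(v_iv'_j)=[v,v'],\quad c_{ij}(v_ia_{jk})=0,\quad c_{jk}(a_{ij}b_{kl})=(ab)_{il},\quad c_{ij}(a_{ij})=\tau(a).
\end{equation}
Let $g$ be the sum of $1\in A$ and the element of $V\otimes V$ dual to the form. Associativity and the identities above say that the rules are well defined and that contractions commute. So $\Sym(W)$ is a contraction algebra. (Strands labeled by an algebra are a standard device, see for instance \cite{SS}.)

\begin{df}
A \emph{loop model} is a star model whose contraction algebra has this form.
\end{df}

Its partition function is a sum over configurations of the following kind. Some edges receive a color from a basis of $V$. The other half-edges are paired at each vertex, and each pair is labeled by an element of $A$. The pairs split the uncolored edges into circuits, and each circuit contributes $\tau$ of the product of its labels.

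The loop models with $A=0$ are the star models of order at most $1$. Their partition functions are the mixed partition functions; the comparison of signs with \cite{RS} is carried out in \cite{W}.

\subsection{The characterizations}
Our results on graph parameters are as follows.

\begin{theorem}\label{thm:main}
Let $f$ be a multiplicative graph parameter of finite rank. Then $f$ is the partition function of a star model. For each integer $d\geq1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $f$ is the partition function of a star model of order at most $d$;
\item[(ii)] there is a $C$ with $\rk M_{f,t}\leq C^t\,t^{(1-1/d)t}$ for all $t\geq1$;
\item[(iii)] $\alpha(f)<1-\frac1{d+1}$.
\end{enumerate}
If $d$ is the least positive integer with these properties, then
\begin{equation}\label{eq:limit}
\lim_{t\to\infty,\ t\text{ even}}\Bigl(\frac{\rk M_{f,t}}{t!^{\,1-1/d}}\Bigr)^{d/t}=\frac{m}{(d-1)!}
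\end{equation}
for an integer $m$, which is positive unless $M_{f,t}=0$ for all $t\geq1$.
\end{theorem}

\begin{theorem}\label{thm:loop}
A multiplicative graph parameter $f$ is the partition function of a loop model if and only if there is a $C$ with $\rk M_{f,t}\leq C^t\,t^{t/2}$ for all $t\geq1$.
\end{theorem}

\section{Examples of star models}\label{sec:ex}

\begin{ex}
Take $V=0$, $A=\C$ and $\tau(1)=x$, and let $h_n$ be the sum of all perfect matchings of $[n]$. The partition function is the circuit partition polynomial $J(G,x)$. For $x\notin\Z$ it is not a mixed partition function \cite{RS}, so $\alpha=\frac12$.
\end{ex}

\begin{ex}
Let $(a_n)_{n\ge0}$ satisfy a linear recurrence with characteristic polynomial $\chi$. Take $A=\C[y]/(\chi)$ with trivial involution and $\tau(y^n)=a_n$, and let $V$ be spanned by an even unit vector $v$. Put $h_n=\sum_{i<j}y_{ij}\prod_{k\neq i,j}v_k$. On graphs without circles, the partition function counts $2$-factors, with weight $a_n$ for each cycle of length $n$.
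\end{ex}

\begin{ex}
We show that every order $d\geq2$ occurs. The \emph{dipole} consists of two vertices joined by $d$ parallel edges. Let $f(G)=1$ if every component of $G$ is a dipole, and $f(G)=0$ otherwise. The fragments consisting of $n$ stars with $d$ legs each index an identity submatrix of $M_{f,dn}$ of size $(dn)!/(d!^nn!)$.

Conversely, consider a fragment with nonzero row. Each of its components is a single edge, a star with $d$ legs, or a dipole in which $k<d$ edges have been cut. In the last case a nonzero entry requires the $k$ ends at one vertex to be joined directly to the $k$ ends at the other. So the row does not change if this component is replaced by a sum of $k!$ disjoint unions of $k$ dipoles, each with one cut edge. Hence the row space is spanned by disjoint unions of three kinds of fragments, of degrees $2$, $2$ and $d$. By \eqref{eq:growth}, $\alpha(f)=1-1/d$.
\end{ex}

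\begin{ex}
Let $f(G)=x^{c(G)}$, where $c(G)$ is the number of components. There is a star model with $W_d=\C$ for all $d\geq1$: contraction merges stars and deletes loops, and a star without legs is replaced by $x$. The rank of $M_{f,t}$ is that of the matrix $(x^{|\rho\vee\rho'|})$ indexed by the set partitions of $[t]$. M\"obius inversion turns this into the diagonal matrix with entries $x(x-1)\cdots(x-|\rho|+1)$. So for $x\notin\Z$ the rank is the Bell number, and $\alpha(f)=1$.
\end{ex}

\section{Three lemmas on twisted commutative algebras}\label{sec:tca}
Fix a complex super vector space $U$ with a basis consisting of countably infinitely many even and countably infinitely many odd vectors. For a field $K$, let $\Form_K$ be the connected tca over $K$ in which $(\Form_K)_T$ is the space of $\C$-linear maps $U^{\otimes T}\to K$.

The first lemma is a twisted version of the criterion of \cite{ESS}, and the proof follows theirs.

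\begin{lemma}\label{lem:ess}
Let $Q$ be a $K$-subalgebra of $\Form_K$ that is closed under inserting vectors of $U$ into legs. Then $Q$ is free, and there is a homomorphism $\Form_K\to Q$ that is the identity on $Q$.
\end{lemma}

\begin{proof}
Let $W$ be a generating system of $Q$. Assume by induction that $H=\Sym(W_{<d})$ maps injectively to $Q$, and put $H'=\Sym(W_{\leq d})$. Then $H'\to Q$ is bijective in degrees at most $d$. We show that it is injective in all degrees.

Let $\partial_{i,u}$ denote insertion of a homogeneous vector $u$ into the leg $i$. It acts on a product through the factor containing $i$, and it maps $W_{\leq d}$ into $H$. These two rules define $\partial_{i,u}$ on $H'$, compatibly with the map to $Q$. For a fixed leg $i$, the maps $\partial_{i,u}$ are jointly injective on $H_T$ for all $T\ni i$, and on $H'_T$ if $|T|=d$.

Suppose that $r\ne0$ is an element of least degree in the kernel of $H'\to Q$. Then $\partial_{i,u}r=0$ for all $i$ and $u$. Write $r=r_n+\dots+r_0$ with $r_k\in H\otimes\Sym^k(W_d)$ and $r_n\neq0$. Here $n\geq1$. The part of $\partial_{i,u}r$ in $H\otimes\Sym^n(W_d)$ is obtained by applying $\partial_{i,u}$ to the $H$-factor of $r_n$. Since it vanishes for all $i$ and $u$, this factor has no legs. So $r_n\in\Sym^n(W_d)$, and the $H$-factor of $r_{n-1}$ has degree $d$.

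Let $B$ be a set of $d$ legs and let $i\in B$. Let $r_B$ be the sum of the terms of $r_n$ having $B$ as a block and the terms of $r_{n-1}$ whose $H$-factor has legs $B$. Thus $r_B\in(W_B\oplus H_B)\otimes\Sym^{n-1}(W_d)$. The part of $\partial_{i,u}r$ in $H_{B\setminus\{i\}}\otimes\Sym^{n-1}(W_d)$ is $(\partial_{i,u}\otimes1)r_B$. Hence $r_B=0$ for all $B$, and so $r_n=0$. This contradiction shows that $Q$ is free. In particular $\Form_K$ is free.

Suppose that a nonzero homogeneous $w\in W_d$ is decomposable in $\Form_K$. Then $w$ lies in a subalgebra generated by finitely many elements of degree less than $d$. As $Q$ is free, the subalgebra generated by $w$ has dimension at least $(dn)!/(d!^nn!)$ in degree $dn$. This contradicts \eqref{eq:growth}. So $W$ extends to a generating system of $\Form_K$, and we may send the new generators to zero.
\end{proof}

The second lemma extracts something canonical from a decomposable element, although a decomposition is far from unique. Related uniqueness results appear in \cite{BDES}.

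\begin{lemma}\label{lem:canonical}
Let $Q$ be a free tca over $K$, and let $Z\subseteq Q_d$ be a nonzero finite-dimensional space of decomposable elements. Then there are $0<e<d$ and a nonzero finite-dimensional subspace $M\subseteq Q_e$ that is preserved by every semilinear automorphism of $Q$ that preserves $Z$.
\end{lemma}

\begin{proof}
Consider all even derivations $D:Q\to Q\otimes N$ with $D(Z)=0$, where $N$ is any species with $N_\emptyset=0$. Let $Q'$ be the intersection of their kernels. By transport of structure, $Q'$ is preserved by the automorphisms in question.

Among the subalgebras that contain $Z$ and are generated by a finite-dimensional subspecies of some generating system, choose one, $H$, for which this dimension is least. Write $Q=H\otimes\Sym(W')$, and let $e$ be the least positive degree with $H_e\neq0$. Since $H$ is a retract of $Q$, the elements of $Z$ are decomposable in $H$. So $e<d$. We show that $Q'_e=H_e$, so that we can take $M=H_e$.

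The derivation $Q\to Q\otimes W'$ that kills $H$ and sends $w\in W'$ to $1\otimes w$ has kernel $H$, because its composition with the product map multiplies each monomial by its number of factors from $W'$. Hence $Q'\subseteq H$.

Suppose that some $D$ as above is nonzero on $H_e$. As an $H$-module, $Q\otimes N=H\otimes N'$ with $N'=\Sym(W')\otimes N$. Since $N'_\emptyset=0$, the choice of $e$ gives $(H\otimes N')_e=N'_e$. Choose an even $\sg_e$-equivariant map $\psi:N'_e\to H_e$ such that $\psi D$ is a nonzero idempotent on $H_e$. Extend $\psi$ by zero to the other degrees of $N'$, and then $H$-linearly to a map $H\otimes N'\to H$.

Now $\xi=\psi D$ is a derivation of $H$ that kills $Z$. Its image lies in the ideal generated by $H_e$. So on $H$ modulo decomposables it is a nonzero idempotent in degree $e$ and zero in all other degrees. Each $H_t$ has finite dimension, so $H$ has a generating system $W^0\oplus W^1$ with $W^1\neq0$, where $W^k$ lies in the generalized eigenspace of $\xi$ for the eigenvalue $k$. A monomial with $k$ factors from $W^1$ lies in the generalized eigenspace for $k$. Hence $Z\subseteq\ker\xi\subseteq\Sym(W^0)$, contrary to the choice of $H$.
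\end{proof}

For the third lemma we need to adjoin vectors formally. For a tca $S$ over $\C$ put
\[
S\la U\ra_T:=\bigoplus_{s\geq0}\bigl(U^{\otimes s}\otimes S_{[s]\sqcup T}\bigr)_{\sg_s},\qquad S(U):=S\la U\ra_\emptyset .
\]
An element of $S\la U\ra$ is a combination of elements of $S$ in which some legs are \emph{capped} by vectors. The species $S\la U\ra$ is a tca containing $S$, and $S(U)$ is a supercommutative algebra. Both constructions preserve inclusions, and they make sense for any super vector space in place of $U$.

Capping the remaining legs of $y\in S\la U\ra_T$ by a tuple $u$ of basis vectors gives a \emph{value} $y(u)\in S(U)$. If $y\ne0$, then capping with distinct basis vectors that do not occur in $y$ gives a nonzero value.

The following fact is due to Snowden \cite{Sn}. We include a proof.

\begin{lemma}\label{lem:nil}
Let $S$ be a tca over $\C$, not necessarily connected, generated by finitely many homogeneous elements all of whose values are nilpotent. Then every product of sufficiently many generators is zero.
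\end{lemma}

\begin{proof}
We use induction on the largest degree $d$ of a generator. The case $d=0$ is clear. Let $d>0$ and $U_0=\C^{1|1}$. Capping at least one leg of a generator with basis vectors of $U_0$ gives finitely many elements of $S\la U_0\ra$. They have degree less than $d$ and nilpotent values. By induction there is an $n$ such that all products of $n$ of them vanish.

Therefore any element of $S$ becomes zero when $nd$ of its legs are capped by the same basis vector of $U_0$. So $S_t$ contains neither the trivial nor the sign representation of $\sg_{nd}$. The irreducible constituents of $S_t$ thus have Young diagrams with fewer than $nd$ rows and fewer than $nd$ columns, and $S_t=0$ for $t\geq(nd)^2$. The generators of degree $0$ are nilpotent, and the lemma follows.
\end{proof}

\section{The structure of nondegenerate contraction algebras}\label{sec:structure}

\subsection{The part of exponential growth}
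Let $S$ be a nondegenerate contraction algebra. We form a category $\cC(S)$ as follows. Start with objects $E\otimes X^{\otimes t}$, where $X$ is a symbol and $E$ is a finite-dimensional super vector space. The morphisms $E\otimes X^{\otimes s}\to E'\otimes X^{\otimes t}$ are the even elements of $\Hom(E,E')\otimes S_{s+t}$, and they are composed by contraction. Then adjoin finite direct sums and images of idempotents.

The category $\cC(S)$ is rigid and symmetric monoidal. Its morphism spaces have finite dimension, $\End(\one)=\C$, and the pairing $(a,b)\mapsto\tr(a\circ b)$ is nondegenerate. We regard an odd element of $S_{s+t}$ as a morphism by twisting its target with $\C^{0|1}$.

Call a morphism $a$ \emph{small} if $\Sch_\lambda(a)=0$ for some Schur functor $\Sch_\lambda$. For an element of $S_{s+t}$ this condition involves only products and permutations of legs. An object is small if its identity is. The trace argument in the next proof goes back to Schrijver \cite{S15}; see also \cite{EP,W}.

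\begin{lemma}\label{lem:small}
There are idempotents $\pi_Y\in\End(Y)$ such that each morphism $a:Y\to Y'$ satisfies $a\circ\pi_Y=\pi_{Y'}\circ a$, and $a$ is small if and only if $a=\pi_{Y'}\circ a$. They are compatible with duality. The small objects form a semisimple symmetric tensor category.
\end{lemma}

\begin{proof}
If $\Sch_\lambda(a)=0$, then $\Sch_\mu(a)=0$ for all $\mu\supseteq\lambda$. Also, $\Sch_\mu(\C^{m|m})=0$ exactly when $\mu$ contains the square of side $m+1$. So $a$ is small if and only if, for some $m$, it is killed by all Schur functors that kill $\C^{m|m}$. The decompositions of $\Sch_\lambda$ on direct sums and tensor products \cite[Section 1]{D02} now show that direct sums and tensor products of small morphisms are small. Smallness is clearly preserved by duality and by composition with arbitrary morphisms. Hence it is also preserved by sums.

The small endomorphisms of $Y$ thus form an ideal $I$. We claim that each nilpotent $a\in I$ has trace zero. If not, then after replacing $a$ by a power we have $\tr(a)\neq0$ and $\tr(a^k)=0$ for all $k\geq2$. For a partition $\lambda$ of $n$ with character $\chi_\lambda$ this gives $\tr\Sch_\lambda(a)=\chi_\lambda(1)\tr(a)^n/n!\neq0$, a contradiction.

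By nondegeneracy, $I$ therefore meets the radical of $\End(Y)$ trivially. So $I$ is a semisimple algebra, and its unit $\pi_Y$ is a central idempotent of $\End(Y)$. Applying this to $Y\oplus Y'$ gives the statements about $\pi$. The small objects are closed under sums, summands, tensor products and duals, and their endomorphism algebras are semisimple. This gives the last statement.
\end{proof}

Write $Y^\sm$ for the image of $\pi_Y$, and $\pi_t\in S_{2t}$ for the idempotent of $X^{\otimes t}$. We call $S$ \emph{closed} if $\pi_t\in S_tS_t$ for all $t$.

We use Deligne's theorem in the following form \cite{D02} (see \cite{C20} for categories that are not finitely generated). A symmetric tensor category over $\C$ in which every object is killed by a Schur functor is equivalent to $\Rep(\Gamma,\epsilon)$. Here $\Gamma$ is an affine supergroup scheme, and $\Rep(\Gamma,\epsilon)$ consists of the finite-dimensional representations on which a given element $\epsilon\in\Gamma(\C)$ acts as the parity operator.

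\begin{proposition}\label{prop:closure}
Let $R$ be a purely even nondegenerate contraction algebra. Then there is a closed nondegenerate contraction algebra $S$, whose spaces and structure maps belong to a semisimple category $\Rep(\Gamma,\epsilon)$, such that $R=S^\Gamma$.
\end{proposition}

\begin{proof}
Let $\omega$ be an equivalence from the small objects of $\cC(R)$ to $\Rep(\Gamma,\epsilon)$, and put $S_T=\omega((X^{\otimes T})^\sm)$. The inclusions $Y^\sm\otimes Y'^{\,\sm}\to(Y\otimes Y')^\sm$ define the products, and functoriality of $Y\mapsto Y^\sm$ defines the contractions. The self-duality of $X^{\otimes T}$ restricts to its small part, so $S$ is nondegenerate. Since $\one$ is small, $S_T^\Gamma=\Hom(\one,X^{\otimes T})=R_T$.

Let $\pi_t^R$ and $\pi_t^S$ be the idempotents for $R$ and for $S$. As a morphism $\one\to X^{\otimes t}\otimes X^{\otimes t}$, the first factors through $(X^{\otimes t})^\sm\otimes(X^{\otimes t})^\sm$. So $\pi_t^R\in S_tS_t$.

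The idempotent $\pi_t^S$ is canonical, so it is fixed by $\Gamma(\C)$. It is central in the superalgebra $S_{2t}$ under composition, so it is killed by every derivation of that superalgebra. In particular it is killed by the Lie superalgebra of the algebraic quotient of $\Gamma$ that acts on $S_{2t}$. Hence $\pi_t^S\in S_{2t}^\Gamma=R_{2t}$. It is small, so $\pi^S_t=\pi^R_t\circ\pi^S_t\in S_tS_t$.
\end{proof}

\subsection{Closed algebras are free}

\begin{theorem}\label{thm:free}
A closed nondegenerate contraction algebra $S$ is free as a tca.
\end{theorem}

The idea is as follows. After generic vectors are adjoined, $S$ becomes free by Lemma~\ref{lem:ess}. A relation in $S$ would force a generator to become decomposable. Lemma~\ref{lem:canonical} would then give new tensors of lower degree that do not depend on the generic vectors, and closedness rules these out.

\begin{proof}
\emph{Step 1: $S$ embeds in a free tca over $\C$.}
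Each algebra homomorphism $\varphi:S(U)\to\C$ gives a tca homomorphism $S\to\Form_\C$, sending $a$ to the form $u\mapsto\varphi(a(u))$. We choose $\varphi$ so that this map is injective.

For each $t\geq1$ and each parity, take a basis $a_1,\dots,a_n$ of that part of $S_t$, if it is nonzero. Put $b=\sum_{\sigma\in\sg_n}\mathrm{sgn}(\sigma)\,a_{\sigma(1)}\cdots a_{\sigma(n)}\in S_{nt}$, with the $k$-th factor on the $k$-th group of $t$ legs. Since products are injective, no power of $b$ is zero. By Lemma~\ref{lem:nil}, $b$ has a value that is not nilpotent.

There are countably many elements $b$, and we may choose these values so that they use pairwise disjoint sets of basis vectors. The maps $S(U_0)\otimes S(U_1)\to S(U_0\oplus U_1)$ are injective, so no product of powers of the chosen values is zero. Invert them and divide by a maximal ideal. The result is a field of countable dimension over $\C$, hence is $\C$. The homomorphism $S\to\Form_\C$ so obtained kills no $b$. So it keeps each basis $a_1,\dots,a_n$ linearly independent.

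From now on we regard $S$ as a sub-tca of $P:=\Form_\C$, which is free by Lemma~\ref{lem:ess}. Contractions will only be used in $S$ and $S\la U\ra$.

\medskip
\emph{Step 2: generic vectors.}
Let $W^P$ be a generating system of $P$. By \eqref{eq:sym}, $P(U)$ is the free supercommutative algebra on the space of completely capped generators. It is thus a polynomial ring tensored with an exterior algebra. So each of its elements is either nilpotent or not a zero divisor, and its quotient by the nilradical is a domain. Let $K\subseteq L$ be the fraction fields of $S(U)$ and $P(U)$ modulo their nilradicals.

Separating the completely capped generators from the others gives
\begin{equation}\label{eq:split}
P\la U\ra_T=P(U)\otimes\Phi_T(U),\qquad\Phi_T(U):=\bigoplus_\rho\bigotimes_{B\in\rho}W^P\la U\ra_B,
\end{equation}
where $\rho$ runs over the partitions of $T$. If $U_0$ and $U_1$ are spanned by disjoint sets of basis vectors, then
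\begin{equation}\label{eq:disjoint}
\Phi_T(U_0)\cap\Phi_T(U_1)=\Phi_T(0)=P_T.
\end{equation}

For $y\in P\la U\ra_T$, let $\bar y\in(\Form_L)_T$ be the form that sends $u$ to the class of $y(u)$. Expand $y$ in a basis of $\Phi_T(U)$ consisting of monomials in homogeneous basis elements of the spaces $W^P\la U\ra_B$. We claim that $\bar y=0$ if and only if all coefficients are nilpotent. One direction is clear. For the other, fix a monomial. Cap the legs with distinct new basis vectors, choosing their parities so that each factor of this monomial becomes an even variable of $P(U)$. Distinct monomials become distinct monomials in variables that do not occur in the coefficients. So if the value is nilpotent, then so is the coefficient of the fixed monomial.

This lets us turn identities between forms into exact identities:
\begin{equation}\label{eq:theta}
\text{if $z\in S\la U\ra_T$ is homogeneous and $\bar z=0$, then $\theta z=0$ for some nonzero $\theta\in S(U)$.}
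\end{equation}
Indeed, the finitely many coefficients of $z$ generate a nilpotent ideal of $P(U)$, and this ideal contains all values of $z$. Let $\theta$ be a longest nonzero product of values of $z$, possibly the empty product. Then $\theta$ is homogeneous and all values of $\theta z$ vanish.

Let $Q\subseteq\Form_K$ be the $K$-span of the forms $\bar y$ with $y\in S\la U\ra$. Lemma~\ref{lem:ess} applies to $Q$. The parity-preserving permutations $\sigma$ of the basis of $U$ act on $S\la U\ra$ and on $K$. They act on forms by $(\sigma F)(u)=\sigma(F(\sigma^{-1}u))$, and then $\sigma\bar y=\overline{\sigma y}$. So they act on $Q$ by semilinear automorphisms that fix the image $\bar S$ of $S$ pointwise.

Let $W$ be a generating system of $S$. We prove by induction on $d$ that
\begin{equation}\label{eq:claim}
K\otimes W_d\ \text{ maps injectively to $Q_d$ modulo decomposables.}
\end{equation}
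This implies the theorem. Indeed, $K\otimes W$ is then part of a generating system of the free tca $Q$, so $\Sym(W)\to S\to Q$ is injective.

Assume \eqref{eq:claim} in degrees less than $d$, and let $I$ be the ideal of $Q$ generated by $\bar S_1,\dots,\bar S_{d-1}$. It is generated by part of a generating system, so $Q/I$ is free.

\medskip
\emph{Step 3: if $0<e<d$, then $(Q/I)_e$ has no nonzero finite-dimensional subspace that is preserved by all $\sigma$.}
Suppose that $M$ is such a subspace. After clearing denominators, a basis of $M$ is represented by $\bar y_1,\dots,\bar y_n$ with homogeneous $y_i\in S\la U_0\ra_e$, where $U_0$ is spanned by finitely many basis vectors. Choose $\sigma$ that moves these basis vectors to a disjoint set, and put $U_1=\sigma U_0$. The forms $\sigma\bar y_i$ also represent a basis of $M$. Put
\[
J:=\sum_{\emptyset\neq B\subseteq[e]}S_B\cdot S\la U\ra_{[e]\setminus B}.
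\]
Then $I_e$ is the $K$-span of $\bar J$. Express $\bar y_1$ in the second basis, clear denominators and apply \eqref{eq:theta}. We obtain
\begin{equation}\label{eq:twobases}
\theta q\,y_1-\sum_i\theta q_i\,\sigma y_i\in J
\end{equation}
with homogeneous $\theta,q,q_i\in S(U)$, where $\theta\neq0$ and $q$ is not nilpotent. We shall show that $\theta y_1\in J$.

Call a homogeneous element $c\in S_{T\sqcup[e]}$ \emph{harmonic} if, for every nonempty $B\subseteq[e]$, its contraction along $B$ with every element of $S_B$ is zero. For $y\in S\la U\ra_e$, let $c\circ y\in S\la U\ra_T$ be the contraction along $[e]$. If $c$ is harmonic, then $c\circ J=0$, and \eqref{eq:twobases} gives
\[
\theta q\,(c\circ y_1)=\sum_i\pm\,\theta q_i\,(c\circ\sigma y_i).
\]
The left side lies in $P(U)\otimes\Phi_T(U_0)$ and the right side in $P(U)\otimes\Phi_T(U_1)$. By \eqref{eq:disjoint}, and since $q$ is not a zero divisor,
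\begin{equation}\label{eq:unmixed}
c\circ(\theta y_1)\in P(U)\otimes P_T.
\end{equation}

Represent $\theta y_1$ by $\sg_s$-invariant elements of the spaces $U^{\otimes s}\otimes S_{[s]\sqcup[e]}$, and let $a\in S_{[s]\sqcup[e]}$ be the coefficient of a basis tensor of $U^{\otimes s}$. By \eqref{eq:unmixed}, $c\circ a$ lies in $E\cdot P_T$ for a finite-dimensional subspace $E\subseteq P_s$. Its powers are therefore killed by the Young symmetrizers that kill the tensor powers of $E$. This is an identity in $P$, hence in $S$. So $c\circ a$ is small, and by Lemma~\ref{lem:small}
\[
c\circ a=\pi_{|T|}\circ c\circ a=c\circ\pi_e\circ a .
\]
Since $S$ is closed, $\pi_e\in S_eS_e$. Harmonicity with $B=[e]$ gives $c\circ\pi_e=0$. So $c\circ a=0$.

Taking $T=[s]$ and contracting the remaining legs, we find that $a$ is orthogonal to all harmonic elements of $S_{[s]\sqcup[e]}$. By nondegeneracy, these span the orthogonal complement of
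\[
\sum_{\emptyset\ne B\subseteq[e]}S_B\cdot S_{[s]\sqcup([e]\setminus B)}.
\]
As $S_{[s]\sqcup[e]}$ has finite dimension, $a$ lies in this sum. This holds for every coefficient $a$, so $\theta y_1\in J$.

Let $\Phi'$ be the quotient of $\Phi_e(U)$ by $\sum_{B\neq\emptyset}S_B\cdot\Phi_{[e]\setminus B}(U)$. The image of $y_1$ in the free module $P(U)\otimes\Phi'$ is killed by $\theta\ne0$, so all its coefficients are nilpotent. Hence $\bar y_1$ lies in the ideal of $\Form_L$ generated by $\bar S_1,\dots,\bar S_e$. Apply a $K$-linear projection $L\to K$ to the values of the forms, and then the retraction $\Form_K\to Q$ of Lemma~\ref{lem:ess}. This gives $\bar y_1\in I$, contrary to the choice of $y_1$.

\medskip
\emph{Step 4: proof of \eqref{eq:claim}.}
Let $Z\subseteq(Q/I)_d$ be the image of the space of those elements of $K\bar S_d$ that are decomposable in $Q$. It has finite dimension and is preserved by all $\sigma$. By Lemma~\ref{lem:canonical} and Step 3, $Z=0$.

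Let $w_1,\dots,w_n$ be a basis of the even or of the odd part of $W_d$. Suppose that $\sum_i\bar q_i\bar w_i$ is decomposable in $Q$, with even $q_i\in S(U)$. Then it lies in $I_d$. We may multiply the $q_i$ by a common denominator, and then \eqref{eq:theta} gives a nonzero $\theta$ with
\[
\sum_i\theta q_i\,w_i\ \in\sum_{\emptyset\neq B\subsetneq[d]}S_B\cdot S\la U\ra_{[d]\setminus B}.
\]
As in Step 3, take the coefficient of a basis tensor of $U^{\otimes s}$. The left side becomes $\sum_ia_iw_i$, where $a_i\in S_s$ is the corresponding coefficient of $\theta q_i$. Contracting the legs $[s]$ with any $b\in S_s$ shows that $\sum_i\la b,a_i\ra w_i$ is decomposable in $S$. So $\la b,a_i\ra=0$ for all $b$, and $a_i=0$. Thus $\theta q_i=0$. Hence $q_i$ is nilpotent and $\bar q_i=0$ for all $i$. This proves \eqref{eq:claim}.
\end{proof}

\section{The growth of edge-connection ranks}\label{sec:rank}
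We first compare a free algebra with its invariants.

\begin{lemma}\label{lem:invariants}
Let $R=S^\Gamma$ be as in Proposition~\ref{prop:closure}, and let $W$ be a generating system of $S$.
\begin{enumerate}
\item[(a)] If $W_e\neq0$, then $\dim R_t\geq t^{(1-1/e)t-o(t)}$ for even $t$.
\item[(b)] If $W$ has top degree $d$ and $m=\dim W_d$, then $\dim R_t$ equals the right side of \eqref{eq:growth} for even $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By semisimplicity we may take $W$ to be $\Gamma$-stable. By Theorem~\ref{thm:free}, $S=\Sym(W)$. As $W\neq0$ we have $g\neq0$, and multiplication by $g$ embeds $R_t$ in $R_{t+2}$. So it suffices to prove the lower bounds for $t$ in an arithmetic progression of even numbers.

(a) The representation $S_{en}$ is self-dual and contains $N=(en)!/(e!^nn!)$ copies of $W_e^{\otimes n}$. Hence $\dim R_{2en}\geq\dim(S_{en}\otimes S_{en})^\Gamma=\dim\End_\Gamma(S_{en})\geq N^2$.

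(b) The upper bound is \eqref{eq:growth}. For the lower bound let $d$ divide $t$. For $\nu=(n_1,\dots,n_d)$ with $\sum_j jn_j=t$, put
\[
|\nu|=\sum_jn_j,\qquad Y_\nu=\bigotimes_jW_j^{\otimes n_j},\qquad N(\nu)=\frac{t!}{\prod_j j!^{n_j}n_j!}.
\]
Then $S_t$ is the direct sum of $N(\nu)$ copies of $Y_\nu$, over polynomially many $\nu$. The matrix coefficients of $S_t$ are polynomials of degree at most $t$ in those of $W$. So the sum of the dimensions of the distinct simple constituents of $S_t$ is at most $t^{O(1)}$.

Thus some simple representation $Z$ has multiplicity at least $t^{-O(1)}\dim S_t$ in $S_t$. By self-duality, so does $Z^*$. Choose $\nu$ and $\nu'$ such that both $N(\nu)[Y_\nu:Z]$ and $N(\nu')[Y_{\nu'}:Z^*]$ are at least $t^{-O(1)}\dim S_t$. We have $\dim Y_\nu\le e^{O(t)}$ and $N(\nu)\leq d^{\,t}t!/|\nu|!$. So \eqref{eq:growth} forces $|\nu|\leq t/d+o(t)$, and likewise for $\nu'$. Moreover,
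\[
N(\nu+\nu')\geq\binom{2t}{t}2^{-|\nu|-|\nu'|}N(\nu)N(\nu').
\]
It follows that
\[
\dim R_{2t}\geq N(\nu+\nu')\,[Y_\nu:Z]\,[Y_{\nu'}:Z^*]\geq4^{(1-1/d)t}(\dim S_t)^2e^{-o(t)}.
\]
By \eqref{eq:growth}, the right side is $e^{o(t)}\dim S_{2t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R_t$ be the space of formal linear combinations of $t$-fragments, modulo the kernel of $M_{f,t}$. Disjoint union and the joining of two open ends preserve these kernels, because both operations can be transferred to the other argument of $*$. So $R$ is a purely even nondegenerate contraction algebra, in which $g$ is the class of a single edge. We have $\dim R_t=\rk M_{f,t}$. By multiplicativity $R_0=\C$, and the class of a graph $G$ is $f(G)$.

Let $S\supseteq R$ be given by Proposition~\ref{prop:closure}. By Theorem~\ref{thm:free}, $S=\Sym(W)$. Let $h_n\in R_n$ be the class of a vertex with $n$ open ends. Then $(S,h)$ is a star model with $p_h=f$.

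(iii)$\Rightarrow$(i). By Lemma~\ref{lem:invariants}(a), $W_e=0$ for all $e\geq d+1$.

(i)$\Rightarrow$(ii). Take any star model $(S',h')$ for $f$. Contracting along the inner edges of a $t$-fragment $F$, with a factor $g$ for each edge joining two open ends, gives an element $h'(F)\in S'_t$. We have $f(F*F')=\la h'(F),h'(F')\ra$. So $\rk M_{f,t}\leq\dim S'_t$, and \eqref{eq:growth} applies.

The implication (ii)$\Rightarrow$(iii) is immediate.

Finally, let $d$ be least. If $W=0$, then $M_{f,t}=0$ for all $t\geq1$. Otherwise the above shows that $W$ has top degree exactly $d$, and Lemma~\ref{lem:invariants}(b) gives \eqref{eq:limit} with $m=\dim W_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
A loop model has order at most $2$, so the argument for (i)$\Rightarrow$(ii) gives the rank bound.

Conversely, assume the bound. Then the nondegenerate model $S$ constructed above has order at most $2$. The space $V=S_1$ carries a nondegenerate even supersymmetric form. The space $S_2$ is an associative superalgebra under composition, with unit $g$. Exchanging the two legs is an involution, and $c_{12}$ is a trace.

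The decomposable elements $S_1S_1$ form a two-sided ideal of $S_2$. This ideal has a unit $\pi$, namely the element dual to the form on $V$. So $\pi$ is a central idempotent, and $S_2=S_1S_1\oplus A$ with $A=(g-\pi)\circ S_2$. The algebra $A$ is stable under the involution, and its elements contract to zero with $V$. Thus $W_1=V$, $W_2=A$ is a generating system of $S$, and it obeys the rules \eqref{eq:looprules} with $\tau=c_{12}$.
\end{proof}

\section{Connections to tensor categories}\label{sec:cat}
In this section $R=S^\Gamma$ is as in Proposition~\ref{prop:closure}, and we assume that $\cC(R)$ is semisimple. Then every nilpotent endomorphism in $\cC(R)$ has trace zero.

\begin{lemma}\label{lem:semisimple}
The category $\cC(S)$ is semisimple.
\end{lemma}

\begin{proof}
Let $Y$ be a direct sum of tensor powers of $X$. Its superalgebra of even and odd endomorphisms over $S$ is $A=\omega((Y\otimes Y^*)^\sm)$. It suffices to show that $A$ is separable. Put $B=A\otimes A^{\mathrm{op}}$. This is a subalgebra of the corresponding superalgebra for $Y\otimes Y^*$, and the trace form is nondegenerate on it.

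Let $Z$ be a small object of $\cC(R)$. Then $\Lambda=(\End(\omega Z)\otimes B)^\Gamma$ is a subalgebra of the endomorphism algebra of $Z\otimes Y\otimes Y^*$ in $\cC(R)$. The trace form is nondegenerate on $\Lambda$, because $\Rep(\Gamma,\epsilon)$ is semisimple. Nilpotent elements of $\Lambda$ have trace zero, so $\Lambda$ is semisimple. Note that $\Lambda$ is the algebra of equivariant endomorphisms of the free right $B$-module $\omega Z\otimes B$.

Let $I$ be the kernel of the multiplication map $B\to A$. It is a $\Gamma$-stable right ideal. Choose $Z$ with $\omega Z=\C\oplus I$. The product map $I\otimes B\to B$ is then an element $x\in\Lambda$ with image $I$. As $\Lambda$ is semisimple, $xyx=x$ for some $y\in\Lambda$. So $I$ is a direct summand of the module $B$, which means that $A$ is separable.
\end{proof}

The next lemma is an instance of the theorem of Marcinkiewicz \cite{M} that a probability distribution with finitely many nonzero cumulants is Gaussian. Here a direct proof is short.

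\begin{lemma}\label{lem:marc}
If a generating system $W$ of $S$ has finite top degree $d$, then $d\leq2$.
\end{lemma}

\begin{proof}
Put $X_t=\C^{1|1}\otimes X^{\otimes t}$. By Lemma~\ref{lem:semisimple},
\[
2\dim S_{s+t}=\dim\Hom(X_s,X_t)=\sum_Z[X_s:Z]\,[X_t:Z],
\]
where $Z$ runs over the simple objects of $\cC(S)$. So the matrix $(\dim S_{s+t})_{s,t}$ is positive semidefinite. By Theorem~\ref{thm:free} and \eqref{eq:exp}, so is the kernel
\[
(z,z')\mapsto\sum_{s,t}\dim S_{s+t}\frac{z^s\,\overline{z'}^{\,t}}{s!\,t!}=e^{w(z+\overline{z'})}
\]
on $\C$. The Cauchy--Schwarz inequality at the points $z/2$ and $\bar z/2$ gives $\operatorname{Re}w(z)\leq w(\operatorname{Re}z)$. Put $z=re^{2\pi i/d}$ and let $r\to\infty$. Since $w$ has degree $d$ and positive leading coefficient, we get $1\leq\cos^d(2\pi/d)$. Hence $d\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
Give $X=Y\oplus Y^*$ its natural symmetric self-duality, and put $R_T=\Hom_\cT(\one,X^{\otimes T})$. As $\cT$ is semisimple and generated by $X$, this is a nondegenerate contraction algebra with $\cC(R)=\cT\boxtimes\sVec$. Let $S=\Sym(W)$ be as above.

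The object $X^{\otimes n}$ is a direct sum of $2^n$ words in $Y$ and $Y^*$. By rigidity, the endomorphism space of each word has the same dimension as $\End(Y^{\otimes n})$. By semisimplicity and Cauchy--Schwarz, $\dim R_{2n}\leq4^n\dim\End(Y^{\otimes n})$. If $W_e\neq0$ for infinitely many $e$, then Lemma~\ref{lem:invariants}(a) gives case (a).

Otherwise $W$ is concentrated in degrees $1$ and $2$, by Lemma~\ref{lem:marc}. Write $\Pi$ for the parity shift in $\cC(S)$. Let $Z_1,\dots,Z_m$ represent the simple summands of $X$ other than $\one$ and $\Pi\one$, up to duality and parity shift. By nondegeneracy their categorical dimensions are nonzero. So $Z_i$ is isomorphic to neither $\Pi Z_i$ nor $\Pi Z_i^*$. If $Z_i$ is self-dual, then its form is symmetric or skew. Replacing $Z_i$ by $\Pi Z_i$ if necessary, we may assume that it is symmetric.

Let $\delta_i$ be the categorical dimension of $Z_i$. Put $\cD_i=\Rep(\mathrm O_{\delta_i})$ if $Z_i$ is self-dual, and $\cD_i=\Rep(\mathrm{GL}_{\delta_i})$ otherwise. These categories are defined for all complex parameters, and their morphism spaces have bases of matching diagrams. Their universal properties \cite[Sections 9 and 10]{D07} give a symmetric monoidal functor
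\[
\Psi:\cD:=\sVec\boxtimes\,\cD_1\boxtimes\dots\boxtimes\cD_m\to\cC(S)
\]
that sends the standard objects to the $Z_i$. There is an object $X_0$ of the form described in (b) with $\Psi(X_0)\cong X$, and it generates $\cD$ together with $\Pi\one$.

By the diagram bases, the tca of even and odd morphisms $\one\to X_0^{\otimes T}$ is free on generators of degree at most $2$. The same is true of $S$. The map between them induced by $\Psi$ is bijective in degrees $1$ and $2$, by Schur's lemma and the choice of the $Z_i$. So it is bijective in all degrees, and $\Psi$ is an equivalence.

If some $\delta_i$ were an integer, then $\cD_i$ would have a tensor functor to $\sVec$. This functor preserves traces, and for reasons of growth it is not faithful. That contradicts nondegeneracy. So all $\delta_i$ lie outside $\Z$, and the inclusion $R\subseteq S$ gives the functor $\cT\to\cD$ required in (b).

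Finally, a functor as in (b) is faithful. Counting matching diagrams then gives $\dim\End(Y^{\otimes n})\leq C^nn!$. In particular (a) and (b) exclude each other.
\end{proof}

The proof gives more than a functor. Since $R=S^\Gamma$, the morphisms between tensor powers of $Y\oplus Y^*$ in $\cT$ are exactly the $\Gamma$-invariant morphisms between their images in $\cD$. The exponent $2$ in (a) cannot be raised. In Deligne's category $\Rep(\sg_\delta)$ with $\delta\notin\Z$, the dimension of $\End(Y^{\otimes n})$ is the number of partitions of $[2n]$, which is $n!^{\,2-o(1)}$.

\section{Concluding remarks}
We have shown that below $t^{(1-o(1))t}$ the edge-connection ranks of multiplicative parameters fall into a discrete sequence of growth classes, each of which is described by finite models. Mixed partition functions form the first class and loop models the second.

For $d\geq3$ we have not solved the equations that the contraction rules of a star model must satisfy, as we did for $d\leq2$. By Lemma~\ref{lem:marc}, the parameters in these classes never have semisimple categories. For $\alpha(f)\geq1$, Theorem~\ref{thm:main} still provides a star model, but this is a normal form and not a classification. The next case to study is that of semisimple categories with $\dim\End(Y^{\otimes n})=n!^{\,2+o(1)}$. It would also be interesting to extend Theorem~\ref{thm:cat} to tensor categories that are not semisimple. Our proof does not do this, because it uses nondegeneracy of the trace form throughout.

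\end{document}
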